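\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Af}{\mathbb A}
\newcommand{\ee}{\mathbf e}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Qed}{\hfill$\Box$\par\medskip}
\newcounter{mysec}
\newcommand{\mysection}[1]{\vskip 0.25in\refstepcounter{mysec}%
\noindent{\large\bf \S\themysec.\ #1}\par\nopagebreak}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\Large\bf The sharpness problem for the Cohn--Elkies bound\\ and the values of quadratic forms}\\
\ \\
\small Claude. Autonomous unpublished manuscript
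\end{center}

\begin{abstract}
We prove that the Cohn--Elkies linear programming bound is strictly larger
than the optimal density of sphere packings of $\RR^d$, periodic or not,
for every $d\ge5$ other than $8$ and $24$. Dimensions $3$ and $4$ being known,
this settles the conjecture that the bound can be sharp only in dimensions
$1$, $2$, $8$ and $24$.
\end{abstract}

\mysection{The sharpness problem}

Cohn and Elkies (2003) bounded the density of sphere packings by means of a
single function. Call a continuous integrable $f:\RR^d\to\RR$
{\em admissible} for the radius $r$ if
$$
f(x)\le0\ \ (|x|\ge r),\qquad \ft f\ge0,\qquad \ft f(0)>0,
$$
where $\ft f(\xi)=\int f(x)\ee(-\inner x\xi)\,dx$ and $\ee(t)=e^{2\pi it}$.
Then an $r$-separated set has at most $f(0)/\ft f(0)$ points per unit volume
(\cite{CE}, and \cite[\S9]{CK} for this class of functions). The bound is
{\em sharp} in dimension $d$ if the infimum of these ratios equals the largest
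density of an $r$-separated set.

It is sharp for $d=1$, for $d=8$ \cite{V}, for $d=24$ \cite{CKMRV1} and, by a
recent preprint \cite{O1}, for $d=2$. It has been conjectured that there are no
other such dimensions (see \cite{L,CDV}).

As far as we know, this conjecture has been verified in the literature in six
dimensions: $d=3,4,5$ by Li \cite{L}, $d=6$ by de Courcy-Ireland, Dostert and
Viazovska \cite{CDV}, and $d=12,16$ by Cohn and Triantafillou \cite{CT}.
In each case a computed lower bound for the linear program is compared with the
density bound of Cohn, de Laat and Salmon \cite{CLS}. In some further
dimensions the linear program is known to exceed the best packing found so far
\cite{CT,L,J}, which leaves room for an undiscovered packing to attain it.
A conjectural explanation of the role of $8$ and $24$ is proposed in \cite{Z}.

\begin{theorem}\label{th:main}
If $d\ge5$ and the Cohn--Elkies bound is sharp in dimension $d$, then $d=8$ or
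$d=24$.
\end{theorem}

Nothing is assumed about the packings, and no smoothness or decay about the
functions beyond admissibility.

Our starting point is the argument of Kolountzakis and Papadimitrakis \cite{KP}
for the Steinhaus tiling problem. If a function tiles with all rotations of a
lattice, its Fourier transform vanishes on whole spheres. The arithmetic of
quadratic forms places a second lattice on those spheres, and Poisson summation
over it gives an impossible level of tiling. A function that makes the
Cohn--Elkies bound sharp turns out to tile with all rotations of an optimal
packing, and we too look for other summation formulas carried by the same
spheres. The integrality of the level, which gives the contradiction in
\cite{KP}, is replaced here by the signs of $f$ and $\ft f$.

Before any arithmetic can be done we must produce a quadratic form. In
\S\ref{s:contact} and \S\ref{s:periodic} we show that sharpness forces an
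optimal packing to be periodic and rational. In \S\ref{s:values} we show that it
is an even unimodular lattice, so that $8\mid d$. These lattices are excluded for
$d\ge152$ in \S\ref{s:large} and, by a different method, for the remaining
$d\ne8,24$ in \S\ref{s:small}. No machine computation is needed.

The proof gives no estimate for the size of the gap. It does not cover $d\le4$,
where a rational quadratic form may be anisotropic at a prime.

\mysection{The key observation}\label{s:key}

For the rest of the paper $d\ge5$, the bound is sharp in dimension $d$, and $r$
is such that the largest density of an $r$-separated set is $1$. Put
$$
k=d/2,\qquad Q(x)=|x|^2/2 .
$$
For a radial function $h$ we write $h[u]$ for its value on the sphere $Q=u$ and
$h'[u]$ for the derivative in $u$. The letters $C,c$ denote positive constants
which may change from line to line.

First, the infimum is attained. Take radial admissible $f_n$ with $f_n(0)=1$ and
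$\ft{f_n}(0)\to1$. Then $|f_n|\le1$ and $\|f_n\|_1\le2|B(0,r)|$. A weak $L^2$
limit $f$ is integrable and satisfies the sign conditions. It has
$\int\ft f\le1$, and $\int_{B(0,R)}f\ge1$ for $R\ge r$. So $f$ is admissible with
$f(0)\le1\le\ft f(0)$, and the Cohn--Elkies bound gives
$$
f(0)=\ft f(0)=1 .
$$
We fix this radial $f$. It is $C^2$ away from $0$, since $\ft f\in L^1$ and the
Fourier transform of the unit sphere is $O(|x|^{-2})$ together with its
derivatives.

The $r$-separated sets form a compact space under local convergence. Averaging
translates of densest packings, we obtain a translation invariant random
$r$-separated set $X$ of mean density $1$. Call every such random set
{\em optimal}. Its autocorrelation is the positive measure $\gamma$ given by
$$
\int h\,d\gamma={\mathbb E}\sum_{x\in X\cap[0,1)^d}\ \sum_{y\in X}h(y-x).
$$
We have $\ft\gamma=\delta_0+\sigma$, where $\sigma\ge0$ and
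$\int|\ft\psi|^2d\sigma$ is the variance of $\sum_{x\in X}\psi(x)$ for Schwartz
$\psi$. For all $a>0$,
\begin{equation}\label{fatou}
\int f(ax)\,d\gamma(x)\ \ge\ a^{-d}\Big(1+\int\ft f(\xi/a)\,d\sigma(\xi)\Big).
\end{equation}
Indeed, Parseval's formula holds for $f(ax)e^{-\epsilon|x|^2}$, whose transform
is non-negative (convolve with a Gaussian and use monotone convergence). Let
$\epsilon\to0$, using monotone convergence on the left and Fatou's lemma on the
right.

For $a=1$ this shows that $f=0$ on $\supp\gamma\setminus\{0\}$ and $\ft f=0$ on
$\supp\sigma$. With $\delta_X=\sum_{x\in X}\delta_x$, almost surely
\begin{itemize}
\item[(A)] $f(x-y)=0$ for distinct $x,y\in X$, and
\item[(B)] $\ft{\delta_X}-\delta_0$ is supported in $\{\ft f=0\}$.
\end{itemize}
Moreover, if $g\in L^1$ and $\ft g=0$ on $\supp\sigma$, the variance formula,
extended by continuity to $g*\psi$, shows that almost surely
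\begin{equation}\label{tiling}
\sum_{x\in X}g(y-x)=\ft g(0),\quad\mbox{a.e.($y$)}.
\end{equation}
In particular $f$ tiles with $X$ and with all its rotations.

As in \cite{KP}, the zeros of $f$ and $\ft f$ depend on $X$ only through two sets
of values of $Q$, and we may sum over anything that lies in those sets. We will
sum over arithmetic progressions in the variable $Q$, a device of Kolountzakis
and Wolff \cite{KW}. For $\im\tau\ge0$ let
$$
F(\tau)=\int f(x)\ee(\tau Q(x))\,dx=\int_\RR P(u)\ee(\tau u)\,du,
$$
where $P(u)=(2\pi)^ku^{k-1}f[u]/\Gamma(k)$ for $u>0$ and $P(u)=0$ otherwise.
Define $F^*$ from $\ft f$ in the same way. The transform of a Gaussian gives
$F(\tau)=(\tau/i)^{-k}F^*(-1/\tau)$, and by induction, for $\im\tau>0$,
\begin{equation}\label{deriv}
F^{(n)}(\tau)=(\tau/i)^{-k}\sum_{l=0}^n(-1)^{n-l}\binom nl
\frac{\Gamma(k+n)}{\Gamma(k+l)}\,\tau^{-n-l}F^{*(l)}(-1/\tau).
\end{equation}
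Since $F(\tau)=O((1+|\tau|)^{-k})$ and $k>2$, both $P$ and $P'$ are bounded and
continuous. For $\im\tau>0$ Poisson summation gives
\begin{equation}\label{comb}
\sum_{j\in\ZZ}\ee(-ju_0/T)F(\tau+j/T)=T\sum_{u\in u_0+T\ZZ}P(u)\ee(\tau u),
\end{equation}
and this may be differentiated once in $u_0$. All of this also holds with $f$
and $\ft f$ exchanged.

The next theorem says that there cannot be too many progressions of zeros. It is
in the spirit of the uniqueness pairs of \cite{KNS}.

\begin{theorem}\label{th:key}
Suppose that $f$ is a Schwartz function and that $D,D^*\subset\RR$ are non-empty
discrete periodic sets. If $f[u]=0$ for all large $u\in D$ and $\ft f[u]=0$ for
all large $u\in D^*$, then $\dens D\cdot\dens D^*\le1$.
\end{theorem}
\Proof
If not, we may dilate $f$ so that both densities equal some $\lambda>1$. Let $D$
consist of the classes $u_1,\dots,u_N$ modulo $T$, so that $\lambda=N/T$. The
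sequences $\ee(-ju_l/T)$ and $j\,\ee(-ju_l/T)$ span the solutions of a linear
recurrence of order $2N$. Hence some combination $c_j=O(1+|j|)$ of them has
$c_0=1$ and $c_j=0$ for $0<|j|<N$. The large zeros of $P$ are double, because of
its sign. So \eqref{comb} gives
\begin{equation}\label{gap}
F(\tau)=E(\tau)-\sum_{|j|/T\ge\lambda}c_jF(\tau+j/T),
\end{equation}
where $E$ is a finite sum of terms $(A+B\tau)\ee(u\tau)$. There is a similar
identity for $F^*$.

Let $s_n=\int(|f|+\ft f)(2\pi Q)^n/\Gamma(k+n)$. Differentiate both identities
$n$ times at $0$ and apply \eqref{deriv} on the right. As $f$ and $\ft f$ have
constant sign outside a ball,
$$
s_n\le C+C\lambda^{-n}\sum_{l=0}^n\binom nl s_l,
$$
with $C$ independent of $n$. For large $n$ the term $l=n$ is absorbed on the
left. Induction then gives $s_n=O(\rho^n)$ for any $\rho>1$ with
$1+\rho<\lambda\rho$. Thus the supremum $\eta$ of those $y$ for which
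$\int(|f|+\ft f)e^{2\pi yQ}<\infty$ is positive, and $F,F^*$ are holomorphic for
$\im\tau>-\eta$.

Suppose $\eta<\infty$ and fix $1<\lambda_1<\lambda$. Write each term of the sum in
\eqref{gap} in terms of $F^*(-1/(\tau+j/T))$. This continues $F$ to the region
$|\re\tau|<\lambda-\lambda_1$, $\im\tau>-\lambda_1^2\eta$, and the same applies to
$F^*$. So both are regular at $-i\eta$. This contradicts Landau's theorem that the
Laplace transform of a function of eventually constant sign is singular at its
abscissa of convergence.

Hence $F$ and $F^*$ are entire. Now $|F(\tau)|=|\tau|^{-k}|F^*(-1/\tau)|$ tends to
$0$ at infinity, so $F=0$, whereas $F(0)=\ft f(0)>0$.
\Qed

\mysection{The contact graph}\label{s:contact}

Join two points of $X$ by an edge if their distance is $r$. Let $V(x)$ be the set
of vectors from $x\in X$ to its neighbours, and put $\kappa=-f'[r^2/2]$.

\begin{lemma}\label{l:local}
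We have $\kappa>0$ and $\int|x|^{3/2}|f|<\infty$. An optimal $X$ almost surely
satisfies
\begin{itemize}
\item[\rm(C)] $\displaystyle\sum_{v\in V(x)}v=0$ and
$\displaystyle\kappa\sum_{v\in V(x)}vv^\top=I$ for all $x\in X$.
\end{itemize}
\end{lemma}
\Proof
Let $J(a)=1-a^{-d}+\int_{r\le|x|<2r}f(ax)\,d\gamma$. This is a $C^2$ function with
$J(1)=0$, and \eqref{fatou} shows that $J\ge0$ near $1$. Hence $J'(1)=0$. The
zeros of $f$ with $|x|>r$ are double, so this reads
$\kappa r^2\gamma\{|x|=r\}=d$, and $\kappa>0$. Also $J(a)=O((a-1)^2)$, and
\eqref{fatou} gives, for $a$ near $1$,
\begin{equation}\label{second}
\int_{|x|\ge2r}|f(ax)|\,d\gamma+\int\ft f(\xi/a)\,d\sigma\le C(a-1)^2 .
\end{equation}
Let $R\ge2r$, $\rho\le cR$ and $R\le|x|<2R$. As $f$ is radial, the mean of $|f|$
on $B(x,\rho)$ is at most $C$ times the mean of $|f(ax)|$ over
$|a-1|\le\rho/R$. Therefore
\begin{equation}\label{shell}
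\rho^{-d}\int_{|h|<\rho}\int_{R\le|x|<2R}|f(x-h)|\,d\gamma(x)\,dh\le C(\rho/R)^2 .
\end{equation}

The $r$-separated sets satisfying (B) form a compact translation invariant family
which does not contain the empty set. So they all meet every ball of some fixed
radius $\rho$, and every such ball has $\gamma$-measure at least $1$. With this
$\rho$, \eqref{shell} yields $\int_{R<|x|<2R}|f|=O(R^{-2})$, whence the moment
bound.

Now $\ft f$ is $C^1$, and its gradient vanishes at $0$ and at its zeros. Thus
\eqref{tiling} applies to $f$ and to $x_jf$. For $x\in X$ and almost all $h$,
$$
\sum_{v\in X-x}f(v-h)=1,\qquad\sum_{v\in X-x}(v-h)f(v-h)=0 .
$$
Let $|h|<\rho$, with $\rho$ small. We have $f(v-h)=\kappa\inner vh+O(\rho^2)$ for
$v\in V(x)$ and $f(v-h)=O(\rho^2)$ for $r<|v|<2r$. Summing \eqref{shell} over
dyadic $R$ shows that the terms with $|v|\ge2r$ contribute $O(\rho^2)$ in absolute
mean over $h$, over $x\in X\cap[0,1)^d$ and over $X$. In this sense
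$$
f(h)+\kappa\sum_{v\in V(x)}\inner vh=1+O(\rho^2),\qquad
-f(h)h+\kappa\sum_{v\in V(x)}\inner vh v=O(\rho^2).
$$
Take the part of the first relation which is odd in $h$, divide both by $\rho$,
and let $\rho\to0$.
\Qed

Fix $\delta>0$ such that $f<0$ for $r<|x|<r+\delta$. Let $\Omega$ be the family of
all $r$-separated sets with (A), (B) and (C). No distance in such a set lies in
$(r,r+\delta)$, so edges are stable under local convergence. Hence $\Omega$ is
compact. It is non-empty and invariant under isometries. By (C) all vertices have
the same degree. By (B), and since $\ft f\ne0$ near $0$,
\begin{equation}\label{uniform}
L^{-d}\sum_{x\in X}\delta_{x/L}\to dx\quad\mbox{as }L\to\infty,
\mbox{ uniformly for }X\in\Omega .
\end{equation}

\begin{lemma}\label{l:graph}
There are $C,c>0$ such that for every $X\in\Omega$:
\begin{itemize}
\item[\rm(i)] any $x,y\in X$ are joined by a path of at most $C|x-y|$ edges which
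stays within distance $C$ of the segment $[x,y]$;
\item[\rm(ii)] for every symmetric matrix $S$, every ball of radius $C$ contains an
edge whose vector $v$ satisfies $|\inner{Sv}v|\ge c\|S\|$.
\end{itemize}
\end{lemma}
\Proof
(i) By (C), for each unit vector $w$ and each $x\in X$ some $v\in V(x)$ has
$\inner vw\ge c$. We can therefore walk from $x$ to within a bounded distance of
any point of $\RR^d$. So every component of the graph is relatively dense.

Suppose that $X=X_1\cup X_2$ is a partition into non-empty sets with no edge
between them. Averaging translates, we get a translation invariant random pair
$(X_1,X_2)$ of non-empty sets, at distance at least $r+\delta$, whose union has
density $1$. Let $K$ be the smallest closed set that almost surely contains
$X_2-X_1$. Choose $t$ at distance $r+\delta/2$ from $K$. Then $(X_1+t)\cup X_2$ is
optimal, and with positive probability it has a distance in $(r,r+\delta)$. This
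contradicts (A).

So every $X\in\Omega$ is connected. By compactness, points at bounded distance are
joined by paths of bounded length. Chaining these along $[x,y]$ gives (i).

(ii) This is Voronoi's argument for perfection. If (ii) fails, compactness gives
$X\in\Omega$ and $S\ne0$ with $\inner{Sv}v=0$ on all edges. We may assume
$\operatorname{tr}S\le0$. For small $\epsilon>0$ the set $(I+\epsilon S)^{1/2}X$ is
$r$-separated. Its density exceeds $1$, since $\det(I+\epsilon S)<1$, which is
impossible.
\Qed

\mysection{Periodicity}\label{s:periodic}

Let $X,X'\in\Omega$ and $W\subset\RR^d$. A {\em matching on $W$} is a map $\phi$
into $X'$, defined on the points of $X\cap W$ and their neighbours, which takes the
neighbours of each $x\in X\cap W$ bijectively onto those of $\phi(x)$. It preserves
the lengths of these edges. By (C) it is harmonic on $X\cap W$ for the graph
Laplacian
$$
\Delta w(x)=\sum_{v\in V(x)}\nabla_vw(x),\qquad\nabla_vw(x)=w(x+v)-w(x).
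$$
If $W$ is convex, Lemma \ref{l:graph}(i) shows that $\phi$ is $C$-Lipschitz away
from a bounded neighbourhood of $\partial W$. The constants in this section depend
only on $\Omega$.

The proof of the next lemma follows the compactness method of Avellaneda and Lin
\cite{AL}.

\begin{lemma}\label{l:rigid}
If $R$ is large and $\phi$ is a matching on $B(z,R)$, there is an isometry $g$ with
$|\phi-g|\le Ce^{-cR}$ on $X\cap B(z,R/2)$.
\end{lemma}
\Proof
Let
$$
E(y,L)^2=\min_g\ L^{-d}\sum_{x\in X\cap B(y,L)}|\phi(x)-g(x)|^2,
$$
the minimum being over isometries. We claim that, given $\epsilon>0$, for all large
$L$ every matching on $B(y,5L)$ satisfies
\begin{equation}\label{improve}
E(y,L)\le\epsilon E(y,4L).
\end{equation}

Take a sequence of counterexamples with $L\to\infty$. We may assume that $y=0$ and
that the identity is the best isometry on $B(0,4L)$. The numbers $\theta=E(0,4L)/L$
are positive and bounded, and we may assume $\theta\to\theta_0\ge0$. Put
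$u(x)=(\phi(x)-x)/\theta$. Then $\Delta u=0$, and $u/L$ is bounded in mean square on
$B(0,4L)$. Here means are sums over points or edges, divided by $L^d$.

Summation by parts against a cutoff gives Caccioppoli's inequality: for fixed
$0<\alpha<\beta$,
\begin{equation}\label{cacc}
\sum_{B(0,\alpha L)}|\nabla w|^2\le
C_{\alpha,\beta}\sum_{B(0,\beta L)}\big(L^{-2}|w|^2+|w||\Delta w|\big).
\end{equation}
So $\nabla u$ is bounded in mean square on $B(0,3L)$. Extend $u$ to be constant on
Voronoi cells and put $U_L(y)=u(Ly)/L$. By Lemma \ref{l:graph}(i),
$\|U_L(\cdot+h)-U_L\|_{L^2(B(0,5/2))}\le C(|h|+1/L)$ for small $h$. By the
Kolmogorov--Riesz theorem a subsequence converges in $L^2(B(0,2))$ to some $U$.

For a test function $\Psi$, (C) shows that the graph Laplacian of $\Psi(x/L)$ is
$(2\kappa L^2)^{-1}(\sum_j\partial_j^2\Psi)(x/L)+O(L^{-3})$. Summing against $u$
and using \eqref{uniform}, we find that $U$ is harmonic in the usual sense, hence
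smooth. On $B(0,7L/4)$ the function $w(x)=u(x)-LU(x/L)$ is $o(L)$ in mean square
and has $\Delta w=O(1/L)$. By \eqref{cacc},
$$
\nabla_vu(x)=DU(x/L)\,v+o(1)\quad\mbox{in mean square on }B(0,3L/2).
$$
Since $\phi$ preserves the lengths of edges,
$2\inner v{\nabla_vu}+\theta|\nabla_vu|^2=0$. Lemma \ref{l:graph}(ii) now gives
$$
DU+DU^\top+\theta_0\,DU^\top DU=0\quad\mbox{on }B(0,3/2).
$$
If $\theta_0>0$, the smooth map $y+\theta_0U(y)$ is an isometry, and we put
$g(x)=x+\theta_0LU(x/L)$. If $\theta_0=0$, then $U(y)=b+Ky$ with $K$ skew, and we
put $g(x)=\theta Lb+e^{\theta K}x$. In both cases $\phi-g=o(\theta L)$ in mean
square on $B(0,L)$. This contradiction proves \eqref{improve}.

By \eqref{uniform}, for large $L$ the supremum of an affine map on $B(y,10L)$ is at
most $C$ times its root mean square on $X\cap B(y,L/2)$. Comparing the best
isometries along chains of overlapping balls, we get
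$E(y,4L)\le C\sup_{|y'-y|\le4L}E(y',L)$, with $C$ independent of $L$. So we can fix
$L$ for which \eqref{improve} gives
$$
E(y,L)\le\tfrac12\sup_{|y'-y|\le4L}E(y',L).
$$
The Lipschitz bound gives $E(y',L)\le CL$ away from the boundary. Iterating,
$E(y,L)\le Ce^{-cR}$ for $|y-z|\le R/2$. One more comparison along chains loses only
a power of $R$, and proves the lemma.
\Qed

\begin{lemma}\label{l:half}
If $\phi$ is a matching on the half-space $\{x_1>0\}$, there is an isometry $g$ with
$gX=X'$ and $\phi=g$ on $X\cap\{x_1>C\}$.
\end{lemma}
\Proof
First we note that $\ft f$ does not have compact support. A measurable set of
positive upper density realizes all large distances \cite{B}. Applying this to small
neighbourhoods of $X$ and using (A), we see that the gaps between the zeros of $f$
along a ray tend to $0$. A non-zero entire function of exponential type cannot have
so many zeros.

Apply Lemma \ref{l:rigid} to the balls $B(z,z_1)$. Along a ray in the direction
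$x_1$ the resulting isometries converge exponentially fast. The limit $g$ is the same
for all rays, since the balls on two rays eventually overlap in a large ball. Thus
$|\phi(x)-g(x)|\le Ce^{-cx_1}$ for large $x_1$, and we may assume that $g$ is the
identity. Deep inside the half-space $\phi$ is injective, and it is onto because
paths of bounded length in $X'$ can be lifted. So for $\psi\in C_c^\infty$ the bounded
function $h=\psi*(\delta_X-\delta_{X'})$ is $O(e^{-cx_1})$. By (B), $\ft h$ is
supported in $\{\ft f=0\}$.

Let $\eta\in\RR^{d-1}$. Since $\ft f$ is non-zero on some sphere of radius greater
than $|\eta|$, it is non-zero on $I\times N$ for an interval $I$ and a neighbourhood
$N$ of $\eta$. For $\ft\vartheta\in C_c^\infty(N)$ put
$$
H(t)=\int_{\RR^{d-1}}h(t,x')\overline{\vartheta(x')}\,dx' .
$$
Then $\ft H$ vanishes on $I$. But $H$ is bounded and decays exponentially as
$t\to+\infty$, so $\ft H$ is the distributional boundary value of a function
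holomorphic in a strip. Hence $H=0$. By a partition of unity this holds for every
$\ft\vartheta\in C_c^\infty$, so $h=0$ and $X=X'$. Finally $\phi(x)=x$ as soon as
$Ce^{-cx_1}<r$.
\Qed

A subshift in which every half-space determines the whole configuration is finite
(see \cite{BL}). We adapt this principle to our setting.

\begin{theorem}\label{th:periodic}
Every $X\in\Omega$ is periodic. If $0\in X$, then $X$ generates a lattice on which
$Q/r^2$ is rational.
\end{theorem}
\Proof
Consider matchings on balls whose radii tend to infinity, viewed from boundary
points. After isometries a subsequence converges to a matching on a half-space, to
which Lemma \ref{l:half} applies. It follows that there is $C_1$ with the following
property. Given $\rho,\epsilon>0$, if $R$ is large enough, $\phi$ is a matching on
$B(0,R)$ and $|z|=R$, then there is an isometry $g_z$ such that, for
$x\in X\cap B(z,\rho)$,
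\begin{itemize}
\item[(a)] $g_z(x)$ is within $\epsilon$ of a point $\phi_z(x)$ of $X'$, and
\item[(b)] $\phi_z(x)=\phi(x)$ if $|x|<R-C_1$.
\end{itemize}

Fix $\rho$ large and then $\epsilon$ small. The map $\phi_z$ is injective and takes
neighbours to neighbours, because no distance lies in $(r,r+\delta)$. All degrees
are equal, so it is a matching on $B(z,\rho/2)$. If $|z-z'|<\rho/2$, then by (b) the
isometries $g_z$ and $g_{z'}$ differ by at most $2\epsilon$ on the points of $X$ in a
ball of radius $\rho/8$ inside $B(z,\rho/2)$. They therefore differ by $O(\epsilon)$
on $B(z,\rho)$, and $\phi_z=\phi_{z'}$ where both are defined.

So the maps $\phi_z$ on the balls $B(z,\rho/4)$ and $\phi$ on $B(0,R-C_1)$ fit
together to a matching on $B(0,R+1)$. Repeating this, we get a matching on $\RR^d$
which agrees with $\phi$ on $B(0,R-C_1)$. By Lemma \ref{l:half}, $\phi$ agrees near
$0$ with an isometry of $X$ onto $X'$.

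Now take $X'=X$. If the balls of a large fixed radius about $x$ and $x'$ in the
contact graph are isomorphic as rooted graphs, the isomorphism is a matching on
$B(x,R)$. Hence a symmetry of $X$ takes $x$ to $x'$. There are finitely many such
rooted graphs, so the symmetry group of $X$ has finitely many orbits on $X$. It is
thus a discrete cocompact group of isometries, and by Bieberbach's theorem it
contains a lattice $\Lambda$ of translations.

Let $0\in X$. A $\QQ$-linear map $\RR^d\to\QQ$ which vanishes on $\Lambda$ takes
finitely many values on $X$ and is harmonic by (C). By the maximum principle it
vanishes on $X$. Hence $X\subset\QQ\Lambda$ (compare \cite{KS}). By Lemma
\ref{l:graph}(ii), $2Q/r^2$ is the only quadratic form equal to $1$ on all edges.
In a basis of $\Lambda$ these conditions are a rational linear system, so its unique
solution is rational.
\Qed

\mysection{The values of the quadratic form}\label{s:values}

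Fix $X\in\Omega$ with $0\in X$. Let $M$ be the lattice it generates and $X^*$ the
support of $\ft{\delta_X}$. Then $X^*$ is a finite union of cosets of the dual
lattice $M^*$, and it contains $M^*$. A uniformly random translate of $X$ is optimal,
and its measure $\ft\gamma$ has mass $1$ at each point of $M^*$. So the argument that
led from \eqref{second} to the moment bound for $f$ now applies to $\ft f$:
\begin{equation}\label{start}
\int(|f|+\ft f)\,Q^{3/4}<\infty .
\end{equation}
In this section we dilate $X$ and $f$ so that $Q$ is rational on $\mathcal V=\QQ M$.

Let $\Af$ be the ring of finite adeles, with $\ft\ZZ$ of measure $1$. Let $\chi$ be
its character with $\chi(t)=\ee(-t)$ for $t\in\QQ$. Multiplication by a non-zero
rational $t$ multiplies the measure of $\Af$ by $|t|^{-1}$. Write
$$
\gamma=\sum_{x\in\mathcal V}w(x)\delta_x,\qquad
\ft\gamma=\sum_{\xi\in\mathcal V}w^*(\xi)\delta_\xi .
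$$
The weights $w,w^*$ are even, non-negative and periodic, with supports $X-X$ and
$X^*$. They extend to locally constant functions of compact support on
$\mathcal V_\Af=\mathcal V\otimes\Af$. By Poisson summation these are Fourier
transforms of each other for the self-dual measure. Using these extensions, put
$$
D=\QQ\cap Q(\supp w),\qquad D^*=\QQ\cap Q(\supp w^*).
$$
Since $d\ge5$, the form $Q$ is isotropic over every $\QQ_p$. So there are
$\omega,\omega'\in\mathcal V_\Af$ with $Q(\omega)=Q(\omega')=0$ and
$\inner\omega{\omega'}=1$, and $Q:\mathcal V_\Af\to\Af$ is an open map. Hence $D$ and
$D^*$ are discrete periodic sets containing $0$. We need the following classical
fact.

\begin{theorem}\label{th:tart}
{\rm(Tartakowsky; for cosets see Chan and Oh \cite{CO})}
Let $Y$ be a coset of a lattice in a positive definite rational quadratic space of
dimension at least $5$. Every sufficiently large rational number which is represented
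by the $p$-adic closure of $Y$ for all $p$ is represented by $Y$.
\end{theorem}

By (A) and (B), therefore, $f[u]=0$ for all large $u\in D$ and $\ft f[u]=0$ for all
large $u\in D^*$.

We now construct new summation formulas on these spheres, by slicing $w$ along the
hyperplanes $\inner x\omega=a$. Write $x=s\omega+z\omega'+x_0$ with
$x_0\perp\omega,\omega'$, so that $Q(x)=sz+Q(x_0)$ and $dx=ds\,dz\,dx_0$. For
rational $a\ne0$ and $b$ let
$$
w_a(u)=\int w\Big(\frac{u-Q(x_0)}a\,\omega+a\omega'+x_0\Big)dx_0,\qquad
c(a,b)=\int_\Af w_a(u)\chi(bu/a)\,du .
$$
The functions $w_a$ are non-negative, locally constant and bounded uniformly in $a$,
and they are supported in $Q(\supp w)$. Also
$$
|c(a,b)|\le c(a,0)\le C/|a|,
$$
and $c(a,b)=0$ unless $a$ and $b$ lie in a fixed group $N^{-1}\ZZ$. Since $w(0)>0$,
some $c(a,0)$ is positive. By Poisson summation
\begin{equation}\label{mu}
\mu_a:=\sum_{u\in\QQ}w_a(u)\delta_u=\sum_bc(a,b)\,\ee(bu/a)\,du
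\end{equation}
is a positive periodic measure on $\RR$ carried by $D$. Define $c^*$ and $\mu^*_a$
from $w^*$ in the same way.

\begin{lemma}\label{l:recip}
If $a,b\ne0$ and $t=b/a$, then $c(a,b)=(t/i)^kc^*(-b,a)$.
\end{lemma}
\Proof
The reciprocity law for Gauss sums, that is, Weil's product formula \cite{We}, states
that
$$
\int\varphi(x)\chi(tQ(x))\,dx=(t/i)^k\int\ft\varphi(\xi)\chi(-Q(\xi)/t)\,d\xi
$$
for locally constant $\varphi$ of compact support on $\mathcal V_\Af$. Take
$\varphi(x)=w(x)\chi(y\inner x\omega)$ with $y\in\Af$. Since $\omega$ is isotropic,
$Q(\xi+y\omega)=Q(\xi)+y\inner\xi\omega$. With
$I_t(z)=\iint w\,\chi(tQ)\,ds\,dx_0$, and $I^*$ defined from $w^*$, we obtain
$$
\int I_t(z)\chi(yz)\,dz=(t/i)^k\int I^*_{-1/t}(z)\chi(-yz/t)\,dz .
$$
By Fourier inversion $I_t(z)=(t/i)^k|t|^{-1}I^*_{-1/t}(-tz)$. Put $z=a$ and note that
$c(a,b)=|a|^{-1}I_t(a)$.
\Qed

\begin{lemma}\label{l:schwartz}
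The function $f$ is a Schwartz function.
\end{lemma}
\Proof
It is enough to show that $\int(|f|+\ft f)Q^n<\infty$ for all $n$. Let $n\ge1$ and
assume this for smaller $n$. Put
$$
m_n(y)=\int|f|(2\pi Q)^ne^{-2\pi yQ},\qquad m^*_n(y)=\int\ft f\,(2\pi Q)^ne^{-2\pi yQ}.
$$
By the induction hypothesis, the derivatives of $F$ and $F^*$ of order less than $n$
are bounded. Those of orders $n$ and $n+1$ are $O((\im\tau)^{-1})$ and
$O((\im\tau)^{-2})$. For real $|t|\ge1$ and $0<y\le1$ we have
$-1/(t+iy)=-1/t+iy/t^2+O(y^2|t|^{-3})$. Hence \eqref{deriv} gives
\begin{equation}\label{approx}
F^{(n)}(t+iy)=(t/i)^{-k}t^{-2n}F^{*(n)}(-1/t+iy/t^2)+O(|t|^{-k}),
\end{equation}
and likewise with $F$ and $F^*$ exchanged.

For $0<y\le N^{-2}$ let
$$
T(a,b)=a^{-2n}c(a,b)\,F^{(n)}\Big(\frac ba+\frac{iy}{a^2}\Big),
$$
and define $T^*$ from $c^*$ and $F^*$. By \eqref{comb} and \eqref{mu},
$\sum_bc(a,b)F(\tau+b/a)=\sum_{u\in D}w_a(u)P(u)\ee(\tau u)$. Only a fixed finite set
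of $u$ contributes on the right. Differentiating $n$ times, we get
\begin{equation}\label{rows}
\sum_bT(a,b)=O(a^{-2n}),\qquad\sum_bT^*(a,b)=O(a^{-2n}),
\end{equation}
uniformly in $y$. By Lemma \ref{l:recip} and \eqref{approx},
$$
T(a,b)-T^*(-b,a)=O\big(|a|^{-2n-1}|a/b|^k\big)\qquad(|b|\ge|a|>0).
$$
For $0<|b|<|a|$ the same bound holds with $a$ and $b$ exchanged on the right. These
errors have a finite sum, independent of $y$.

For fixed $y$ the double series of $T$ and $T^*$ converge absolutely. Indeed,
$a^{-2n}(m_n+m_n^*)(y/a^2)=O_y(|a|^{-3/2})$, by \eqref{start} if $n=1$ and by the
induction hypothesis if $n\ge2$. This takes care of the terms with $|b|\le|a|$, and
every other term differs by a summable error from one of these in the other series.

We may therefore sum \eqref{rows} over $a$ and subtract. The terms with $b\ne0$ cancel
up to $O(1)$, which leaves $\sum_a(T(a,0)-T^*(a,0))=O(1)$. Here the opposite signs of
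$f$ and $\ft f$ enter: $i^{-n}F^{(n)}(iy)=-m_n(y)+O(1)$, while
$i^{-n}F^{*(n)}(iy)=m^*_n(y)$. Thus
$$
\sum_{a\ne0}a^{-2n}\big(c(a,0)\,m_n(y/a^2)+c^*(a,0)\,m_n^*(y/a^2)\big)=O(1).
$$
All terms are non-negative. Letting $y\to0$ completes the induction.
\Qed

\begin{theorem}\label{th:unimodular}
Every $X\in\Omega$ is a translate of an even unimodular lattice.
\end{theorem}
\Proof
Let $a_0$ be the least $|a|$ with $c(a,0)>0$, and $b_0$ the least $|a|$ with
$c^*(a,0)>0$. Let $\mu=\mu_a\ne0$ with $|a|=a_0$. By Lemma \ref{l:recip}, if $b\ne0$
and $c(a,b)\ne0$ then $|b|\ge b_0$. So $\mu$ has no non-zero frequency of modulus less
than $\lambda=b_0/a_0$.

We claim that $\dens D\ge\lambda$, with equality only if $D=\lambda^{-1}\ZZ$. Let $T$
be a common period of $D$ and $\mu$, let $u_1,\dots,u_n$ be the classes of $D$ modulo
$T$, and suppose $n/T\le\lambda$. The Fourier coefficients $\mu(j)$ of $\mu$ on
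$\RR/T\ZZ$ then vanish for $0<|j|<n$. Write $\prod_l(z-\ee(u_l/T))=\sum_jp_jz^j$, so
that $|p_0|=p_n=1$. Integrating its squared modulus at $z=\ee(u/T)$ against $\mu$ gives
$$
0\ \ge\ \mu(0)\sum_{0<j<n}|p_j|^2+2\big(\mu(0)-|\mu(n)|\big).
$$
So the polynomial is $z^n+p_0$ and $\mu(n)\ne0$. Hence $D$ is a progression and
$n/T=\lambda$. As $0\in D$, the claim follows.

In the same way $\dens D^*\ge1/\lambda$, with equality only if $D^*=\lambda\ZZ$. By
Lemma \ref{l:schwartz} and Theorem \ref{th:key} both equalities hold. After another
dilation $D=D^*=\ZZ$.

Now $Q$ is integral on $X-X$, so $M$ is an even lattice. It is integral on
$M^*\subset X^*$, so $M=M^*$. If $\xi\in X^*$, then $Q$ is integral on $\xi+M$, which
forces $\xi\in M$. Thus $X^*=M^*$, the set $X$ is $M$-periodic, and $X=M$. The original
$X$ had density $1$, so the two dilations cancel.
\Qed

We return to the normalization $f(0)=\ft f(0)=1$. By Theorem \ref{th:unimodular},
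$4\mid k$. Put
$$
\ell=\lfloor k/12\rfloor,\qquad m=\ell+1 .
$$
An even unimodular lattice has a non-zero vector with $Q\le m$ (Siegel; see
\cite{MOS}). So $f$ is a radial Schwartz function with
\begin{equation}\label{final}
f(0)=\ft f(0)=1,\qquad\ft f\ge0,\qquad f[u]\le0\ \ (u\ge m).
\end{equation}
To prove Theorem \ref{th:main} it remains to show that this is impossible unless $k=4$
or $k=12$.

\mysection{Dimension $d\ge152$}\label{s:large}

Here $k\ge76$. The idea of bounding a Mellin transform in a strip comes from the
asymptotic analysis of the linear program in \cite{O2}. We need an explicit version.

The function $\ft f-f$ is not zero, for otherwise $f$ and $\ft f$ would both have
compact support. Let $g$ be its positive multiple with $\|g\|_1=1$. Then $\ft g=-g$,
$g(0)=\int g=0$, and $g\ge0$ where $Q\ge m$. Consequently $\int_{Q<m}|g|\ge1/2$. We show
that this integral is smaller.

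The function $\mathcal M(z)=\int g(x)(2\pi Q(x))^{-z}dx$ is holomorphic for $\re z<k+1$.
Integrating the identity $\ft g=-g$ against Gaussians gives
$\Gamma(z)\mathcal M(z)=-\Gamma(k-z)\mathcal M(k-z)$. So
$G(z)=\mathcal M(z)/\Gamma(k-z)$ satisfies $G(k-z)=-G(z)$. On both lines $z=it$ and
$z=k+it$ we therefore have
$$
\log|G|\le A(t):=-\log|\Gamma(k+it)| .
$$
Moreover $A''(t)=\re\sum_{j\ge0}(k+j+it)^{-2}\le\beta:=1/(k-\frac12)$. For each $t_0$ the
harmonic function of $s+it$
$$
A(t_0)+A'(t_0)(t-t_0)+\tfrac\beta2\big((t-t_0)^2+s(k-s)\big)
$$
thus majorizes $\log|G|$ on both lines. It does so in the whole strip, where
$\log|G|\le C(1+|t|)$. Evaluate it at $t=t_0$ and at the integer $s=k/4$. This gives
$$
|\mathcal M(s+it)|\le e^{3\beta k^2/32}\prod_{j=1}^s|k-j+it|^{-1}
\le1.22\Big(\frac{1.67}k\Big)^s\Big(1+\frac{t^2}{k^2}\Big)^{-s/2}.
$$
For the last step we used $\beta k^2\le k+0.51$, Stirling's bound
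$$
\frac{\Gamma(k)}{\Gamma(3k/4)}\ge\frac{\sqrt3}2\,e^{-1/(9k)}\Big(\frac{64k}{27e}\Big)^s,
$$
and $27e^{11/8}/64<1.67$.

We have $\int(1+t^2/k^2)^{-s}dt\le k\sqrt{\pi/(s-1)}$. The Cauchy--Schwarz inequality and
Plancherel's theorem in the variable $\log(2\pi Q)$ now give
$$
\int_{Q<m}|g|\le(2\pi m)^s\Big(\frac1{4\pi s}\int|\mathcal M(s+it)|^2dt\Big)^{1/2}
\le\frac{1.22}{(\pi(s-1))^{1/4}}\Big(\frac{10.5\,m}k\Big)^s .
$$
For $k=76,80$ we have $m=7$, and for $k\ge84$ we have $m\le k/12+k/84$. So $10.5\,m\le k$
in all cases. As $s\ge19$, the integral is less than $0.45$, a contradiction.

\mysection{Dimension $d\le144$}\label{s:small}

Here $k\le72$. We use two more summation formulas. The first creates zeros of $f$ and
$\ft f$, and the second is carried by those zeros and the origin. Both are checked on the
Gaussians $\ee(\tau Q)$, $\im\tau>0$, which span a dense subspace of the radial Schwartz
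functions \cite[Lemma 2.2]{CKMRV2}.

Let $q=\ee(\tau)$. The space $M_k$ of modular forms of weight $k$ for $SL_2(\ZZ)$ has
dimension $m$, and it contains a unique form $\Theta=1+\sum_{n\ge m}A_nq^n$.

\begin{lemma}\label{l:positive}
If $4\mid k$ and $k\le72$, then $A_n>0$ for all $n\ge m$.
\end{lemma}
\Proof
Put $\nu=k-1$. The Eisenstein series is $E_k=1+C_k\sum\sigma_\nu(n)q^n$ with $C_k>0$,
which settles $\ell=0$. Let $1\le\ell\le6$, so that $\nu\ge12\ell-1\ge11\ell$. Write the
cusp form $(E_k-\Theta)/C_k$ as $\sum b_nn^{\nu/2}q^n$. Then
$$
\sum_{j\le\ell}b_j^2=\sum_{j\le\ell}\sigma_\nu(j)^2j^{-\nu}\le1.01\,\ell^\nu,
$$
and it suffices to prove $b_n^2<n^\nu$ for $n>\ell$.

By Petersson's formula \cite[Ch.~3]{I}, the functionals $b_i$ on the $\ell$-dimensional
space of cusp forms have, for a suitable inner product, the Gram matrix
$$
K(i,j)=\delta_{ij}+2\pi\sum_{c\ge1}\frac{S(i,j;c)}c\,J_\nu\Big(\frac{4\pi\sqrt{ij}}c\Big),
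$$
where $S(i,j;1)=1$ and $|S(i,j;c)|\le c$. From $|J_\nu(x)|\le\min(1,(x/2)^\nu/\nu!)$, the
contribution of $c$ is at most $\min\big(2\pi,(1.56\sqrt{ij}/(\ell c))^\nu\big)$ in
modulus. Comparison with an integral gives $K(n,n)\le12n/\ell$ for $n\ge\ell$.

We bound the block $1\le i,j\le\ell$ from below. The terms $c\ge2$ contribute at most
$\ell\sum_{c\ge2}(1.56/c)^{11\ell}<0.07$ to each row. For $c=1$ put $x=4\pi\sqrt{ij}$.
Watson's inequality \cite[\S8.5]{Wa},
$J_\nu(\nu\operatorname{sech}\alpha)\le e^{-\nu(\alpha-\tanh\alpha)}(2\pi\nu\tanh\alpha)^{-1/2}$,
implies
$$
0<2\pi J_\nu(x)\le\sqrt{2\pi/y}\ e^{-y^3/(3\nu^2)},\qquad y=\sqrt{\nu^2-x^2},\quad0<x<\nu .
$$

\noindent\underline{\bf Case 1:} $i=j$.
The first positive zero of $J_\nu$ exceeds $\nu+1.85\nu^{1/3}$ \cite{QW}. For
$12\le k\le72$ this is larger than $\pi k/3\ge x$, so the term is positive.

\noindent\underline{\bf Case 2:} $\{i,j\}=\{\ell-1,\ell\}$.
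Then $y^2\ge(12\ell-1)^2-158\ell(\ell-1)\ge213$, and the term is less than $0.66$.

\noindent\underline{\bf Case 3:} all other pairs.
Then $\ell\ge3$ and $x^2\le158\ell(\ell-2)$. Hence $y^2\ge751$ and $y^2/\nu^2\ge0.247$, and
the term is less than $0.051$.

By Gershgorin's theorem the least eigenvalue of the block is at least
$1-0.07-0.66-4\cdot0.051>0.06$. Our cusp form therefore has squared norm at most
$1.01\,\ell^\nu/0.06$, and $b_n^2\le202(n/\ell)\ell^\nu$. This is less than $n^\nu$ for
$n>\ell$, because $(n/\ell)^{\nu-1}\ge(1+1/\ell)^{10\ell}\ge1024$.
\Qed

The modularity of $\Theta$ gives
$f(0)+\sum A_nf[n]=\ft f(0)+\sum A_n\ft f[n]$. By \eqref{final} and Lemma
\ref{l:positive}, $f[n]=\ft f[n]=0$ for all integers $n\ge m$. The zeros with $n>m$ are
double. So $h=f+\ft f$ satisfies the hypotheses of the next theorem, and $h(0)=2$. The
inequality $k/4\ge2m$ holds for every multiple of $4$ except $k=4$ and $k=12$. Hence the
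next theorem completes the proof of Theorem \ref{th:main}.

\begin{theorem}\label{th:last}
Let $4\mid k$ and $k/4\ge2m$. Let $h$ be a radial Schwartz function on $\RR^{2k}$ with
$\ft h=h$. If $h[n]=0$ for all integers $n\ge m$ and $h'[n]=0$ for all integers $n>m$, then
$h(0)=0$.
\end{theorem}
\Proof
We use quasimodular forms of depth two, as in \cite{V,CKMRV2}, and a Wronskian estimate of
the kind familiar from extremal quasimodular forms \cite{P}. Recall that
$E_2(-1/\tau)=\tau^2E_2(\tau)+\zeta\tau$ with $\zeta=6/(\pi i)$. For $G_0\in M_{k+2}$,
$G_1\in M_k$ and $G_2\in M_{k-2}$ put
\begin{align*}
\Phi&=G_0+G_1E_2+G_2E_2^2=\sum\alpha_nq^n,&
\Phi_1&=\zeta(G_1+2G_2E_2)=\sum\beta_nq^n,\\
Y&=\tau^2\Phi+\tau\Phi_1+\zeta^2G_2,&
Z&=2\tau\Phi+\Phi_1 .
\end{align*}
In weight $k$, the substitution $\tau\mapsto-1/\tau$ takes $(\Phi,Z,Y)$ to $(Y,-Z,\Phi)$,
and $\tau\mapsto\tau+1$ takes it to $(\Phi,\,Z+2\Phi,\,Y+Z+\Phi)$. Both maps have
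determinant $1$. So the Wronskian $W$ of $\Phi,Z,Y$ lies in $M_{3k+6}$. If
$(G_0,G_1,G_2)\ne0$ then $\Phi\ne0$, by the algebraic independence of $E_2,E_4,E_6$. The
rule for $\tau\mapsto\tau+1$ then shows that $\Phi,Z,Y$ are linearly independent, so
$W\ne0$.

Put $N=k/4$. The triples $(G_0,G_1,G_2)$ form a space of dimension $N+1$. Choose a non-zero
one satisfying the $N$ conditions
$$
\alpha_0=\dots=\alpha_{N-m}=0,\qquad\beta_1=\dots=\beta_{m-1}=0 .
$$
Suppose $\beta_0=0$. Since $N-m\ge m$, the three columns of the Wronskian would be
$O(|q|^{N-m+1})$, $O(|\tau||q|^m)$ and $O(|\tau|^2)$. Then $W$ would vanish at the cusp to
order at least $N+1>(3k+6)/12$, against the valence formula. So $\beta_0\ne0$.

The coefficients $\alpha_n,\beta_n$ grow polynomially, so
$$
\mathcal L(\psi)=\sum_{n\ge0}\Big(\frac{\alpha_n}{\pi i}\,\psi'[n]+\beta_n\psi[n]\Big)
$$
is continuous on radial Schwartz functions. Its value at $\ee(\tau Q)$ is $Z(\tau)$, and
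therefore $\mathcal L(\ft\psi)=-\mathcal L(\psi)$ for all $\psi$. It follows that
$0=\mathcal L(h)=\beta_0h(0)$.
\Qed

\end{document}
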